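\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem*{rema}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}

\title{Branching and dilatation of maps in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a quasiregular map with a branch point is distorted by an amount that does not degenerate with the dimension $n\ge3$: its linear and outer dilatations are at least an absolute constant $c>1$, and its maximal dilatation is at least $c^{n-1}$. When the inner dilatation is subexponential in $n$, we obtain the sharp bound $(2-o(1))^n$ for the outer one. We also construct branched maps whose linear dilatation tends to $\sqrt2$. The lower bounds come from an isoperimetric differential inequality on the sphere.
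\end{abstract}

\maketitle

\section{Introduction}

Holomorphic functions have critical points, but by Liouville's theorem a conformal map in dimension $n\ge3$ never branches. This rigidity survives perturbation: Gol'dshtein \cite{Gol} and Martio, Rickman and V\"ais\"al\"a \cite{MRV} proved that a map which is close enough to being conformal is locally injective. How close is close enough, and does the answer deteriorate as the dimension grows?

The original proofs use compactness in a fixed dimension. Rajala \cite{Raj} found an explicit threshold $1+\varepsilon(n)$, which is the best general one we know of in the literature; see \cite[\S1.3]{GP}, and \cite{Hei} for background. A sharp threshold is known for maps of bounded length distortion \cite{KLT,Ten}. To our knowledge, it has remained open whether general maps admit a threshold independent of $n$. We shall show that they do.

\subsection{Dilatations and branching}

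A continuous map $f$ from a domain of $\R^n$ to $\R^n$ is \emph{quasiregular} if it lies in $W^{1,n}_{\mathrm{loc}}$ and $|Df|^n\le KJ_f$ almost everywhere, for some constant $K$. Here $|Df|$ is the largest singular value of $Df$, and we write $\ell(Df)$ for the smallest. Quasiregular maps will always be assumed nonconstant. The \emph{outer}, \emph{inner} and \emph{linear} dilatations are
\[
K_O=\operatorname{ess\,sup}\frac{|Df|^n}{J_f},\qquad
K_I=\operatorname{ess\,sup}\frac{J_f}{\ell(Df)^n},\qquad
H=\operatorname{ess\,sup}\frac{|Df|}{\ell(Df)},
\]
and the \emph{maximal} dilatation is $K=\max(K_O,K_I)$. They satisfy
\begin{equation}\label{eq:compare}
K^{\frac1{n-1}}\le H\le\min(K_O,K_I).
\end{equation}
The \emph{branch set} $B_f$ consists of the points where $f$ is not a local homeomorphism, and $f$ is \emph{branched} if $B_f\neq\emptyset$.

\subsection{Winding maps}

Our results are to be compared with the \emph{winding maps}, given in cylindrical coordinates on $\R^2\times\R^{n-2}$ by
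\[(r,\theta,z)\mapsto(r,2\theta,\lambda z),\qquad 1\le\lambda\le2.\]
They are branched, and have
\[H=2,\qquad K_I=2\lambda^{n-2},\qquad K_O=2(2/\lambda)^{n-2}.\]
The choice $\lambda=\sqrt2$ gives $K=2^{n/2}$. The choice $\lambda=1$ gives $K_I=2$, which Martio's conjecture predicts to be the least inner dilatation of a branched map. Note that the bound $K_I\ge2$ would only yield $K_O\ge H\ge2^{1/(n-1)}$, so it does not answer our question for $K_O$ or $H$.

\subsection{Description of the results}

Throughout the article, $n\ge3$.

\begin{theo}[Dimension-free threshold]\label{theo:gap}
There is an absolute constant $c>1$ such that every branched quasiregular map, in every dimension $n\ge3$, satisfies
\[K(f)\ge c^{\,n-1},\qquad H(f)\ge c,\qquad K_O(f)\ge c.\]
For all large enough $n$ these inequalities hold with $c=11/10$.
\end{theo}

In particular, the least maximal dilatation of a branched map grows exponentially with $n$.

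\begin{rema}
By Zorich's theorem \cite{Zor}, an entire quasiregular map with $H<c$ is then a homeomorphism of $\R^n$. Using almost isometric charts, one also sees that a quasiregular map with $H<c$ between closed connected Riemannian manifolds is a covering.
\end{rema}

When the inner dilatation is not too large, the exponential rate can be determined exactly.

\begin{theo}[Sharp rate]\label{theo:sharp}
There is an absolute constant $C$ such that every branched quasiregular map satisfies
\[K_O(f)^{1/n}\ge2-C\sqrt{\frac{\log(nK_I(f))}{n}}.\]
\end{theo}

The winding map with $\lambda=1$ shows that the number $2$ cannot be increased. Since $K_O\le K_I^{n-1}$, the theorem also gives $K_I\ge2-O(\sqrt{\log n/n})$, which falls short of Martio's conjecture.

All winding maps have $H=2$. Moreover, a map whose singular values stay in a fixed interval $[a,b]$ with $b<2a$ is not branched \cite{KLT}. One could therefore expect $2$ to be the threshold for the linear dilatation, but this is not the case.

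\begin{theo}[Upper bounds]\label{theo:upper}
Let $H_n$ be the infimum of $H(f)$ over branched quasiregular maps in dimension $n$. Then $H_n<2$ for all $n\ge3$, and $\limsup_n H_n\le\sqrt2$.
\end{theo}

\begin{rema}
Thus both $H_n$ and the $n$-th root of the least maximal dilatation lie asymptotically between $11/10$ and $\sqrt2$. We do not determine their limits. In small dimensions our method adds nothing to the known lower bounds, on which we rely to obtain a single constant $c$.
\end{rema}

The main tool is the argument of Kloeckner's main quasiconformal inequality \cite{Klo}, which he traces back to work of Gromov and Pansu on the Ahlfors lemma. The isoperimetric inequality and the dilatation bound combine into a differential inequality for the volume of the image of a ball. Once volumes are expressed through radii, this inequality involves the dimension only through $K_I^{1/(n-1)}$. In high dimension a volume factor of subexponential size hardly changes a radius, so that crude volume estimates give precise metric ones.

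\subsubsection*{Organization of the paper}
Section \ref{sec:tools} collects notation and standard facts. Section \ref{sec:iso} contains the isoperimetric argument, and Section \ref{sec:main} the proofs of Theorems \ref{theo:gap} and \ref{theo:sharp}. Section \ref{sec:upper}, which is independent of the others, proves Theorem \ref{theo:upper}.

\section{Toolbox}\label{sec:tools}

\subsection{Notations and geometry of caps}

Let $S\subset\R^{n+1}$ be the unit $n$-sphere, $d$ its geodesic distance and $B(x,\rho)$ its open balls. Volumes are denoted by $|\cdot|$, and $\sigma=|\cdot|/|S|$ is the normalized volume of $S$. Let $\omega$ be the volume of the unit $(n-1)$-sphere. Then $|S|\le2\omega$, and the unit ball of $\R^n$ has volume $\omega/n$.

For $\xi\in S$, set
\[s_\xi(x)=-\artanh(x\cdot\xi)=\log\tan\frac{d(x,\xi)}2,\qquad C(\xi,s)=\{s_\xi<s\}.\]
We have $|\nabla s_\xi|=\cosh s_\xi$. The cap $C(\xi,s)$ has perimeter $\omega\cosh^{1-n}s$ and volume
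\[v(s)=\omega\int_{-\infty}^s\cosh^{-n}t\dd t.\]
For a measurable set $A\subset S$, define $\phi(A)\in[-\infty,+\infty]$ by $v(\phi(A))=|A|$. Note that $\phi(S\setminus A)=-\phi(A)$.

For $t\ge0$ we have $\cosh(s+t)\ge e^{-t}\cosh s$, whence
\begin{equation}\label{eq:growth}
v(s+t)\le e^{nt}v(s).
\end{equation}
For $s,t\ge0$ we have $\cosh(s+t)\ge\cosh s\cosh t$, whence $v(-s)\le\frac12|S|\cosh^{-n}s$. Define $\eta=\eta_n>0$ by $\cosh^n\eta=30n^3$. We obtain the following form of the concentration of measure:
\begin{equation}\label{eq:conc}
\sigma(A)\ge\frac1{60n^3}\quad\Longrightarrow\quad\phi(A)\ge-\eta\ \text{ and }\ \phi(S\setminus A)\le\eta.
\end{equation}
From $1+\eta^2/2\le\cosh\eta\le e^{\eta^2/2}$ we get
\begin{equation}\label{eq:eta}
n^{-1/2}\le\eta=O\big(\sqrt{\log n/n}\big),\qquad \eta^{-1/n}\le2.
\end{equation}

\subsection{Quasiregular maps}

We use freely the basic theory, for which we refer to \cite{Ric}. A quasiregular map is open and discrete, it satisfies the change of variables formula, and $B_f$ and $f(B_f)$ are null sets. The local index $i(x,f)$ is a positive integer, which equals $1$ exactly when $x\notin B_f$. For a self-map of $S$, the indices in each fiber add up to the degree. We need four further results.

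\begin{enumerate}
\item[(a)] For each $n\ge3$, the infimum of $K(f)$ over branched maps is greater than $1$ \cite{Gol,MRV}.
\item[(b)] If $f$ is branched, then $f(B_f)$ has positive $(n-2)$-dimensional Hausdorff measure, and some branch point has index at most $(\frac n{n-2})^{n-1}K_I\le9K_I$. See \cite{MRV} and \cite[III.5]{Ric}.
\item[(c)] If $i(x_0,f)=N$, then some sequence of rescalings
\[x\mapsto\big(f(x_0+r_kx)-f(x_0)\big)/R_k\]
converges locally uniformly to a quasiregular map $F:\R^n\to\R^n$ with $F^{-1}(0)=\{0\}$, $i(0,F)=N$ and $F(x)\to\infty$ as $x\to\infty$ \cite{GMRV}. Neither $K_I$ nor $K_O$ increases in the limit \cite[VI.8]{Ric}.
\item[(d)] If $F:S\to S$ is quasiregular and $\psi$ is smooth, then
\[F_*\psi(w)=\sum_{F(x)=w}i(x,F)\,\psi(x)\]
is continuous and lies in $W^{1,n}(S)$. See \cite[pp.~263--268]{HKM}, and \cite{KP} for manifolds.
\end{enumerate}

Facts (b) and (c) allow us to replace any branched map by a global one of a simple kind.

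\begin{lemm}\label{lemm:model}
Let $f$ be branched. There is a quasiregular map $F:S\to S$ with $K_I(F)\le K_I(f)$ and $K_O(F)\le K_O(f)$, of degree $N$ with $2\le N\le9K_I(f)$, such that $F$ is branched and each point of $F(B_F)$ has exactly one preimage.
\end{lemm}

\begin{proof}
Consider all quasiregular maps in dimension $n$ whose inner and outer dilatations do not exceed those of $f$. Let $N$ be the least index of a branch point of such a map. By (b), $2\le N\le9K_I(f)$.

Apply (c) at a point of index $N$. The limit $F$ extends by $F(\infty)=\infty$ to a quasiregular self-map of $\R^n\cup\{\infty\}$, which we identify conformally with $S$. Its degree is $i(0,F)=N$. By minimality, every branch point of $F$ has index at least $N$, and is therefore alone in its fiber.
\end{proof}

\subsection{Functions attached to the fibers}

Let $F:S\to S$ be quasiregular of degree $N$. For $\xi,w\in S$, set
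\[u_\xi(w)=\min_{F(x)=w}s_\xi(x),\qquad D(w)=\diam F^{-1}(w),\]
the diameter being measured in $\R^{n+1}$. Observe that $\{u_\xi<s\}=F(C(\xi,s))$.

\begin{lemm}\label{lemm:energy}
The function $D$ and the bounded truncations of $u_\xi$ are continuous and lie in $W^{1,n}(S)$. Moreover, for all real $a<b$,
\[\int_{\{a<u_\xi<b\}}|\nabla u_\xi|^n\le K_I\,\omega\,(b-a),\qquad\int_S|\nabla D|^n\le2^{n+1}K_I\,\omega.\]
\end{lemm}

\begin{proof}
Near each point outside the closed null set $F(B_F)$, the map $F$ has $N$ quasiconformal inverse branches $g_j$, and $|Dg_j|^n\le K_IJ_{g_j}$. The function $G=\max_j|Dg_j|$ thus satisfies $\int_SG^n\le K_I|S|$.

Let $h_\xi(w)=\max\{x\cdot\xi:F(x)=w\}$. It is the uniform limit, as $k\to\infty$, of the functions $\frac1k\log F_*(e^{k\,x\cdot\xi})$. By (d) these are continuous Sobolev functions, and their gradients are convex combinations of the $\nabla(g_j\cdot\xi)$. Hence $h_\xi$ is continuous, lies in $W^{1,n}$, and $|\nabla h_\xi|\le G$.

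The function $D=\sup_\xi(h_\xi+h_{-\xi})$ is a uniform limit of finite maxima, so it has the same regularity and $|\nabla D|\le2G$. This gives the second bound.

Finally, $u_\xi=-\artanh h_\xi$ is locally the minimum of the functions $s_\xi\circ g_j$. Almost everywhere, its gradient is that of a branch achieving the minimum. Summing over the branches and changing variables, we get
\[\int_{\{a<u_\xi<b\}}|\nabla u_\xi|^n\le K_I\int_{\{a<s_\xi<b\}}|\nabla s_\xi|^n=K_I\,\omega\,(b-a).\qedhere\]
\end{proof}

\subsection{Degree and averages}

The next lemma is the classical reason why a self-map of the sphere with Lipschitz constant less than $2$ has degree $0$ or $\pm1$; see \cite[Chapter 2]{Gro}.

\begin{lemm}\label{lemm:degree}
If $F:S\to S$ is continuous and has degree at least $2$, there are points $x,y$ with $d(x,y)\le\pi/2$ and $F(y)=-F(x)$.
\end{lemm}

\begin{proof}
Assume there are none. The map $F$ is onto, so for each $w$ we can choose $y_w\in F^{-1}(-w)$. Then $-y_w\cdot x>0$ for all $x\in F^{-1}(w)$. By compactness, this remains true for all $x$ in the preimage of a neighborhood of $w$.

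A partition of unity now gives a continuous map $h:S\to\R^{n+1}$ with $h(F(x))\cdot x>0$ for all $x$. Thus $(h/|h|)\circ F$ is homotopic to the identity, which forces $\deg F=\pm1$.
\end{proof}

We also need Morrey's averaging estimate, in a form whose constants do not depend on $n$.

\begin{lemm}\label{lemm:average}
Let $\psi\in W^{1,n}(S)$ be continuous, and set
\[M(\rho)=\sup_{x\in S}\Big(\frac1{|B(x,\rho)|}\int_{B(x,\rho)}|\nabla\psi|^n\Big)^{1/n}.\]
Then for all $x,y\in S$ and $0<r\le1$,
\[|\psi(x)-\psi(y)|\le\frac r{\sin r}\Big(d(x,y)M(r)+2\int_0^rM(\rho)\dd\rho\Big).\]
\end{lemm}

\begin{proof}
Let $\mu_{x,\rho}$ be the law of $\exp_x(\rho z)$, where $z$ is uniform in the unit ball of $T_xS$. Set $m(x,\rho)=\int\psi\dd\mu_{x,\rho}$.

The density of $\mu_{x,\rho}$ is at most $(\rho/\sin\rho)^{n-1}/|B(x,\rho)|$. By H\"older's inequality, for $\rho\le r$,
\[\int|\nabla\psi|\dd\mu_{x,\rho}\le\frac r{\sin r}M(\rho).\]
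The left-hand side bounds $|\partial_\rho m|$, because $\exp_x(\rho z)$ moves with speed at most $1$ as $\rho$ varies. It also bounds $|\nabla_xm|$, because $x$ can be moved along a geodesic by plane rotations, which move every point with speed at most $1$. These computations hold for smooth $\psi$, and by approximation for our $\psi$.

Since $m(x,\rho)\to\psi(x)$ as $\rho\to0$, it remains to integrate from $(x,0)$ to $(x,r)$, then to $(y,r)$, then to $(y,0)$.
\end{proof}

\section{Images of caps}\label{sec:iso}

We now run the argument of \cite{Klo} on the sphere. We state it for a function rather than a map, because our maps are not injective and because it will be used twice. In this form it is a version of the classical symmetrization inequality for conformal capacity \cite{Geh}.

\begin{lemm}\label{lemm:iso}
Let $u\in W^{1,n}(S)$ be continuous, and let $a<b$ be such that $\{u\le a\}$ and $\{u\ge b\}$ have positive volume. Then
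\[\omega\,(b-a)^n\le\big(\phi(\{u<b\})-\phi(\{u\le a\})\big)^{n-1}\int_{\{a<u<b\}}|\nabla u|^n.\]
\end{lemm}

\begin{proof}
For $t\in(a,b)$, set
\[\Phi(t)=\phi(\{u<t\}),\qquad V(t)=v(\Phi(t)),\qquad E(t)=\int_{\{a<u<t\}}|\nabla u|^n.\]
These functions are finite and nondecreasing. For $a<s<t<b$, the isoperimetric inequality of $S$, the coarea formula and H\"older's inequality give
\[\int_s^t\omega\cosh^{1-n}\Phi(\tau)\dd\tau\le\int_{\{s<u<t\}}|\nabla u|\le\big(V(t)-V(s)\big)^{\frac{n-1}n}\big(E(t)-E(s)\big)^{\frac1n}.\]
Divide by $t-s$ and let $t\to s$, at a point $s$ where $\Phi$ and $E$ are differentiable. Since $V'=\omega\,\Phi'\cosh^{-n}\Phi$, the hyperbolic cosines cancel and we are left with
\[\omega^{1/n}\le(\Phi')^{\frac{n-1}n}(E')^{\frac1n}\quad\text{almost everywhere.}\]
Integrate over $(a,b)$ and apply H\"older's inequality again. The claim follows, since the integral of the derivative of a nondecreasing function is at most its increment.
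\end{proof}

\begin{coro}\label{coro:caps}
Let $F:S\to S$ be quasiregular with $K_I(F)\le Q^{n-1}$. For all $\xi\in S$ and $s<s_0$,
\[\phi\big(F(C(\xi,s))\big)\le\phi\big(F(C(\xi,s_0))\big)-\frac{s_0-s}Q.\]
\end{coro}

\begin{proof}
We can assume the right-hand side is finite. Apply Lemma \ref{lemm:iso} to a truncation of $u_\xi$, with $a=s$ and $b=s_0$, and use Lemma \ref{lemm:energy}.
\end{proof}

\section{Branched maps}\label{sec:main}

Both lower bounds will follow from one inequality with a free parameter.

\begin{theo}[Main branching inequality]\label{theo:main}
Let $f$ be a branched quasiregular map with dilatations $K_I$ and $K_O$. Set $Q=K_I^{1/(n-1)}$ and assume $140\,Q\eta\le1$. Then for all $0<r\le1$,
\[2\le(9K_IK_O)^{1/n}\,e^{141\eta}\,\frac r{\sin r}\Big(\frac2r\Big)^{1-\frac1Q}\Big(1+\frac{4Qr}\pi\Big).\]
\end{theo}

Corollary \ref{coro:caps} controls the images of small caps as soon as it controls those of large ones. The difficulty is that a map of degree $N\ge2$ could send a cap much smaller than a hemisphere onto the whole sphere.

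The branch values prevent this. They form a set of codimension at most two, over which the fibers are single points. After a M\"obius change of the target, concentration of measure makes most fibers small. The map then behaves like a homeomorphism as far as volumes are concerned. This bounds its mean stretch, and Lemma \ref{lemm:degree} forces that bound to be at least $2$.

\begin{proof}
Let $F$ and $N$ be given by Lemma \ref{lemm:model}. Composing $F$ on either side with an orientation-preserving M\"obius transformation preserves all the properties stated there.

\medskip\noindent\emph{Step 1: normalizing the target.}
View the target as $\R^n\cup\{\infty\}$, with $\infty\notin F(B_F)$. By (b) and Frostman's lemma \cite[Chapter 8]{Mat}, the compact set $F(B_F)$ carries a nonzero measure for which the ratio of the mass of a closed ball to the $(n-2)$-th power of its radius is bounded.

Choose a ball on which this ratio is at least half its supremum, and send it to the unit ball by a similarity. Restricting and normalizing the measure, we obtain a probability measure $\nu$, carried by the branch values in the closed unit ball, such that
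\[\nu(\bar B(w,t))\le2t^{n-2}\qquad\text{for all }w\in\R^n,\ t>0.\]
We identify the target with $S$ by the standard stereographic projection, and keep it fixed from now on.

\medskip\noindent\emph{Step 2: most fibers are small.}
We claim that, however the source is normalized,
\begin{equation}\label{eq:small}
\sigma(\{D\ge69\,Q\eta\})<\frac1{60n^3}.
\end{equation}

Let $\nu_t$ be the law of $w+tz$, where $w$ has law $\nu$ and $z$ is independent and uniform in the unit ball of $\R^n$. Its Lebesgue density is at most $2n/(\omega t^2)$. The function $D$ vanishes on the support of $\nu$. Since the $n$-energy is conformally invariant, Lemma \ref{lemm:energy} gives, with Euclidean gradients,
\begin{align*}
\int D\dd\nu_{1/n}
&\le\int_0^{1/n}\!\!\int|\nabla D|\dd\nu_t\dd t
\le\int_0^{1/n}\Big(\frac{2n}{\omega t^2}\,2^{n+1}K_I\,\omega\Big)^{1/n}\dd t\\
&\le\frac{6\,(4n^3)^{1/n}Q}n\le\frac{30\,Q}n.
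\end{align*}
The first inequality is clear for smooth functions and extends to $D$ by approximation. The last integral converges because $n\ge3$.

Set $a=60Q/n$. By Markov's inequality, $\nu_{1/n}(\{D\le a\})\ge\frac12$. The set $\{D\le a\}$ therefore meets the ball of radius $1+\frac1n$ in a set of Lebesgue measure at least $\omega/(4n^3)$. On that ball, the spherical volume has density $(2/(1+|w|^2))^n\ge e^{-2}$. Hence
\[\sigma(\{D\le a\})\ge\frac1{8e^2n^3}\ge\frac1{60n^3}.\]

Let $b>a$ satisfy $\sigma(\{D\ge b\})\ge1/(60n^3)$. Lemmas \ref{lemm:iso} and \ref{lemm:energy}, together with \eqref{eq:conc}, give
\[(b-a)^n\le(2\eta)^{n-1}\,2^{n+1}K_I.\]
By \eqref{eq:eta}, we get $b\le a+8Q\eta\le68Q\eta$. This proves \eqref{eq:small}.

\medskip\noindent\emph{Step 3: normalizing the source.}
The measure $\mu=\frac1NJ_F\,\sigma$ is a probability measure without atoms. By Hersch's lemma \cite{Her}, we can precompose $F$ with a M\"obius transformation so that $\int x\dd\mu(x)=0$.

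Fix $\xi\in S$ and let $A=\{x:x\cdot\xi\le1/n\}$. Then
\[0=\int x\cdot\xi\dd\mu\ge-\mu(A)+\frac{1-\mu(A)}n.\]
Since each point has at most $N$ preimages, it follows that $\sigma(F(A))\ge\mu(A)\ge1/(n+1)$.

By \eqref{eq:small}, the points $w\in F(A)$ with $D(w)<69Q\eta$ form a set of $\sigma$-measure at least $1/(60n^3)$. All the preimages of such a point satisfy $x\cdot\xi<70Q\eta$. Set $\theta=\artanh(70Q\eta)$; our assumption gives $\theta\le140Q\eta$ and $\theta\le\artanh\frac12<0.55$. The points $w$ above lie outside $F(C(\xi,-\theta))$, so by \eqref{eq:conc}
\begin{equation}\label{eq:start}
\phi\big(F(C(\xi,-\theta))\big)\le\eta\qquad\text{for all }\xi\in S.
\end{equation}

\medskip\noindent\emph{Step 4: conclusion.}
Let $0<\rho\le1$ and $s=\log\tan(\rho/2)$. Then $s<-0.6<-\theta$ and $B(\xi,\rho)=C(\xi,s)$. Corollary \ref{coro:caps} and \eqref{eq:start} give
\[\phi\big(F(B(\xi,\rho))\big)\le\eta+\frac{s+\theta}Q\le s+\gamma|s|+141\eta,\qquad\text{where }\gamma=1-\frac1Q.\]
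Using \eqref{eq:growth} and $e^{|s|}\le2/\rho$, we deduce
\[\int_{B(\xi,\rho)}|DF|^n\le K_ON\,|F(B(\xi,\rho))|\le\Lambda^n\Big(\frac2\rho\Big)^{n\gamma}|B(\xi,\rho)|,\]
where $\Lambda=(9K_IK_O)^{1/n}e^{141\eta}$.

Let $x,y$ be given by Lemma \ref{lemm:degree}, and set $\psi=d(F(\cdot),F(x))$. Then $\psi(x)=0$, $\psi(y)=\pi$ and $|\nabla\psi|\le|DF|$. We can thus apply Lemma \ref{lemm:average} with $M(\rho)\le\Lambda(2/\rho)^\gamma$. Since $\int_0^r(2/\rho)^\gamma\dd\rho=Qr(2/r)^\gamma$, we obtain
\[\pi\le\Lambda\,\frac r{\sin r}\Big(\frac2r\Big)^\gamma\Big(\frac\pi2+2Qr\Big),\]
which is the desired inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:gap}]
Suppose $f$ is branched and $K(f)\le(11/10)^{n-1}$. Then $Q\le11/10$, so Theorem \ref{theo:main} applies when $n$ is large. With $r=1/10$ it gives
\[2\le9^{1/n}e^{141\eta}\cdot1.21\cdot1.002\cdot20^{1/11}\Big(1+\frac{0.44}\pi\Big)<1.82\cdot9^{1/n}e^{141\eta}.\]
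As $\eta\to0$, this is false for all $n$ greater than some absolute $n_0$. In those dimensions, every branched map has $K(f)>(11/10)^{n-1}$.

Fact (a) covers the finitely many dimensions $3\le n\le n_0$, and yields a single constant $c>1$ for the bound on $K$. The bounds on $H$ and $K_O$ follow from \eqref{eq:compare}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:sharp}]
Set $\tau=\log(nK_I)/n$. Since $K_O\ge1$ and $C$ can be taken large, we can assume that $\tau$ is smaller than any given absolute constant. Then
\[\eta=O(\sqrt\tau),\qquad Q=1+O(\tau),\qquad(9K_I)^{1/n}=1+O(\tau),\]
and Theorem \ref{theo:main} applies. Taking $r=\sqrt\tau$, we have $(2/r)^{1-1/Q}=1+O(\tau\log\frac1\tau)$. Therefore $2\le K_O^{1/n}\,(1+O(\sqrt\tau))$.
\end{proof}

\section{Branched maps of small linear dilatation}\label{sec:upper}

Iwaniec \cite{Iwa} discovered that when $n\ge3$, the linear dilatation of a matrix can decrease in both directions along a rank-one line. We adapt his observation so that it can be iterated, using up one dimension at each step.

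For an open set $\mathcal U$ of $n\times n$ matrices, let $\mathcal U^{lc}$ be the smallest set that contains $\mathcal U$, and that contains a segment whenever it contains its endpoints and these differ by a matrix of rank one. We use the basic theorem of convex integration for open sets \cite{MS}, \cite[\S5]{Mul}:
\begin{enumerate}
\item[(e)] If $\mathcal U$ is open and bounded, $A\in\mathcal U^{lc}$, and $\Omega$ is a bounded convex domain, then there is a Lipschitz map $g:\bar\Omega\to\R^n$ with $g(x)=Ax$ on $\partial\Omega$ and $Dg\in\mathcal U$ almost everywhere.
\end{enumerate}

Fix $p\ge1$ and $0<\varepsilon\le1/10$, and set $\Psi(X,Y)=(X^p+Y^p)^{1/p}$.

\begin{lemm}\label{lemm:split}
There is $\kappa=\kappa(p,\varepsilon)>0$ with the following property. For all $X,Y\in[\varepsilon,1]$, the matrix $\diag(e^{-Y},1,e^X)$ is the midpoint of two matrices $A_\pm$ of positive determinant whose difference has rank one. Their singular values $e^{-Y_\pm},e^{Z_\pm},e^{X_\pm}$ satisfy
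\[|X_\pm-X|,\ |Y_\pm-Y|,\ |Z_\pm|\le\frac\varepsilon2,\qquad\Psi(X_\pm,Y_\pm)\le\Psi(X,Y)-\kappa.\]
\end{lemm}

\begin{proof}
Write $(a_1,a_2,a_3)=(e^{-Y},1,e^X)$ and $A=\diag(a_1,a_2,a_3)$. For any matrix $P$, the singular values of $A+tP$ are
\[a_i+tP_{ii}+t^2\sum_{j\ne i}\Big(\frac{(P_{ij}+P_{ji})^2}{4(a_i-a_j)}+\frac{(P_{ij}-P_{ji})^2}{4(a_i+a_j)}\Big)+O(t^3).\]
This is the usual expansion of simple eigenvalues, applied to the symmetric $6\times6$ matrix with off-diagonal blocks $A+tP$ and its transpose.

Let $q_1=1/\partial_Y\Psi$ and $q_3=1/\partial_X\Psi$, and put $b_i=\sqrt{a_iq_i}$ for $i=1,3$. For a parameter $k$, take
\[P=(b_1,-k,b_3)\otimes(b_1,k,b_3).\]
The extreme singular values $e^{X(t)}$ and $e^{-Y(t)}$ of $A+tP$ then satisfy
\begin{align*}
X(t)&=X+q_3t+\Big(\frac{k^2q_3}{1+a_3}+O(1)\Big)t^2+O_k(t^3),\\
Y(t)&=Y-q_1t-\Big(\frac{k^2q_1}{1+a_1}+O(1)\Big)t^2+O_k(t^3).
\end{align*}
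All the estimates are uniform on $[\varepsilon,1]^2$, and the terms $O(1)$ do not depend on $k$. The first-order terms cancel in $\Psi$, and
\[\Psi(X(t),Y(t))=\Psi(X,Y)-\Big(\frac{k^2}{1+a_1}-\frac{k^2}{1+a_3}+O(1)\Big)t^2+O_k(t^3).\]
Now $\frac1{1+a_1}-\frac1{1+a_3}\ge\tanh\frac\varepsilon2$. It suffices to choose $k$ large, then $t$ small, and to set $A_\pm=A\pm tP$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:upper}]
Cut $\R^2$ into $2m$ sectors by the rays $\theta=j\pi/m$. Let $L:\R^2\to\R^2$ be linear on each sector, and equal to $(r,\theta)\mapsto(r/\sqrt2,2\theta)$ on these rays. Set $f_0=L\times\mathrm{id}_{\R^{n-2}}$. On each sector, $Df_0$ has positive determinant and singular values $e^{-Y_0},e^{X_0},1,\dots,1$, where $X_0$ and $Y_0$ tend to $\log\sqrt2$ as $m\to\infty$.

For $h>1$, let $\mathcal U_h$ be the set of matrices with $\det A>0$, $|A|<3$ and $|A|<h\,\ell(A)$. It is open, bounded, and invariant under rotations on both sides, so $\mathcal U_h^{lc}$ has the same invariance.

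Suppose that the values of $Df_0$ lie in $\mathcal U_h^{lc}$. Apply (e) in the part of the unit ball lying over each sector. The resulting maps glue to a Lipschitz quasiregular map $f$ with $H(f)\le h$, equal to $f_0$ on the walls. This map takes the same value at $(r,0,z)$ and $(r,\pi,z)$, so it is branched at the origin. Hence $H_n\le h$.

\medskip\noindent\emph{The bound $H_n<2$.}
Take $p=1$ and $\varepsilon=1/10$. Apply Lemma \ref{lemm:split} once, to the two extreme singular directions of $Df_0$ and one of the others. Both resulting matrices have linear dilatation at most $e^{X_0+Y_0-\kappa}$. Letting $m\to\infty$ gives $H_n\le2e^{-\kappa}<2$.

\medskip\noindent\emph{The asymptotic bound.}
Fix any $p$ and $\varepsilon$, take $m$ large, and assume $n\ge2+1/\kappa$. Apply the lemma repeatedly to every matrix obtained, each time using the two extreme singular directions and a singular direction not used before, whose singular value is therefore $1$. Stop as soon as $\min(X,Y)<\varepsilon$.

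The quantity $\Psi(X,Y)$ starts below $1$ and drops by at least $\kappa$ at each step. So $X$ and $Y$ stay below $1$, and the process ends after at most $1/\kappa$ steps, before the unused directions run out.

Each final matrix has $X,Y\ge\varepsilon/2$, and its other singular values lie in $[e^{-\varepsilon/2},e^{\varepsilon/2}]$. Its linear dilatation is therefore
\[e^{X+Y}\le e^{\max(X,Y)+\varepsilon}\le e^{\Psi(X_0,Y_0)+\varepsilon}.\]
By backward induction, the values of $Df_0$ lie in $\mathcal U_h^{lc}$ for every $h>e^{\Psi(X_0,Y_0)+\varepsilon}$. Letting $m\to\infty$, we get
\[\limsup_{n\to\infty}H_n\le\exp\big(2^{1/p}\log\sqrt2+\varepsilon\big).\]
It remains to let $p\to\infty$ and $\varepsilon\to0$.
\end{proof}

\begin{thebibliography}{GMRV}

\bibitem[Geh]{Geh} F. W. Gehring, \emph{Symmetrization of rings in space}, Trans. Amer. Math. Soc. 101 (1961), 499--519.

\bibitem[Gol]{Gol} V. M. Gol'dshtein, \emph{The behavior of mappings with bounded distortion when the distortion coefficient is close to one}, Sibirsk. Mat. Zh. 12 (1971).

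\bibitem[Gro]{Gro} M. Gromov, \emph{Metric structures for Riemannian and non-Riemannian spaces}, Birkh\"auser, 1999.

\bibitem[GP]{GP} A. Guerra and E. Prywes, \emph{On the optimal conformal capacity of linked curves}, arXiv:2305.17015.

\bibitem[GMRV]{GMRV} V. Ya. Gutlyanski\u{\i}, O. Martio, V. I. Ryazanov and M. Vuorinen, \emph{Infinitesimal geometry of quasiregular mappings}, Ann. Acad. Sci. Fenn. Math. 25 (2000), 101--130.

\bibitem[Hei]{Hei} J. Heinonen, \emph{The branch set of a quasiregular mapping}, Proc. ICM 2002, arXiv:math/0304333.

\bibitem[HKM]{HKM} J. Heinonen, T. Kilpel\"ainen and O. Martio, \emph{Nonlinear potential theory of degenerate elliptic equations}, Dover, 2006.

\bibitem[Her]{Her} J. Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris 270 (1970), 1645--1648.

\bibitem[Iwa]{Iwa} T. Iwaniec, \emph{The failure of lower semicontinuity for the linear dilatation}, Bull. London Math. Soc. 30 (1998), 55--61.

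\bibitem[KP]{KP} I. Kangasniemi and P. Pankka, \emph{Uniform cohomological expansion of uniformly quasiregular mappings}, Proc. London Math. Soc. 118 (2019), 701--728.

\bibitem[KLT]{KLT} A. Kauranen, R. Luisto and V. Tengvall, \emph{On BLD-mappings with small distortion}, Complex Anal. Synerg. 7 (2021).

\bibitem[Klo]{Klo} B. R. Kloeckner, \emph{Curvatures and anisometry of maps}, arXiv preprint, March 2014.

\bibitem[MRV]{MRV} O. Martio, S. Rickman and J. V\"ais\"al\"a, \emph{Topological and metric properties of quasiregular mappings}, Ann. Acad. Sci. Fenn. Ser. A I 488 (1971).

\bibitem[Mat]{Mat} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem[M\"ul]{Mul} S. M\"uller, \emph{Variational models for microstructure and phase transitions}, in Lecture Notes in Math. 1713, Springer, 1999.

\bibitem[M\v S]{MS} S. M\"uller and V. \v Sver\'ak, \emph{Attainment results for the two-well problem by convex integration}, in Geometric analysis and the calculus of variations, International Press, 1996.

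\bibitem[Raj]{Raj} K. Rajala, \emph{The local homeomorphism property of spatial quasiregular mappings with distortion close to one}, Geom. Funct. Anal. 15 (2005), 1100--1127.

\bibitem[Ric]{Ric} S. Rickman, \emph{Quasiregular mappings}, Springer, 1993.

\bibitem[Ten]{Ten} V. Tengvall, \emph{A self-contained proof to Martio's conjecture in the class of BLD-maps}, arXiv:2208.07072.

\bibitem[Zor]{Zor} V. A. Zorich, \emph{M. A. Lavrent'ev's theorem on quasiconformal space maps}, Mat. Sb. 74 (1967), 417--433.

\end{thebibliography}

\end{document}
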